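\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[framemethod=tikz]{mdframed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{wrapper}{\begin{mdframed}[hidealllines=true,backgroundcolor=gray!20,roundcorner=10pt]}{\end{mdframed}}
\newcommand{\tO}{\tilde O}
\newcommand{\tOmega}{\tilde\Omega}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\chain}{\mathrm{chain}}
\newcommand{\eps}{\varepsilon}

\title{Beyond $\sqrt n$: Distributed Lower Bounds for Cores and Degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The $k$-cores and the degeneracy of an $n$-node network can be computed in $O(n)$ CONGEST rounds. Unconditional lower bounds have stopped at $\tOmega(\sqrt n)$, and Blin et al.\ recently posed the challenge of passing this barrier. Two questions arise for networks of diameter $D$:
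\begin{itemize}
\item Can these problems be solved in $\tO(\sqrt n+D)$ rounds, as MST can?
\item Can they at least be solved in polynomially fewer than $n$ rounds whenever $D$ is polynomially smaller than $n$?
\end{itemize}
We show that the answer to both is no. Every randomized algorithm needs $\tOmega(n^{3/4})$ rounds for $D=O(\log n)$, and $\tOmega(\min\{n,(nD)^{2/3}\})$ rounds for every $D\ge20$. In particular, the complexity is $\tilde\Theta(n)$ for $D\ge\sqrt n$. We also show that a $(2-\eps)$-approximation needs $\tOmega(\sqrt{nD})$ rounds, whereas a $(2+\eps)$-approximation is known to take $\tO(D)$.

Our proofs use the moving cuts of Haeupler, Wajc and Zuzic. We apply one cut polynomially many times, to successive intervals of a single execution, and show that the resulting delays add up.
\end{abstract}

\section{Introduction}

Core decomposition is a standard tool of large-scale network analysis~\cite{Seidman,MDM}. The \emph{$k$-core} of a graph is what remains after repeatedly deleting vertices of degree less than $k$. The \emph{core number} of a vertex is the largest $k$ for which it survives, and the \emph{degeneracy} is the largest core number. Deletions are easy to carry out by message passing, and all core numbers can be computed in $O(n)$ rounds~\cite{MDM}.

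For many other global problems, the linear-time algorithm was only the starting point. MST and its relatives have complexity $\tilde\Theta(\sqrt n+D)$ on $n$-node networks of diameter $D$~\cite{KP,PR,DHK}.\footnote{The symbols $\tO$, $\tOmega$ and $\tilde\Theta$ hide factors polylogarithmic in $n$. Logarithms are in base two.} Haeupler, Wajc and Zuzic~\cite{HWZ21} explained this bound on every topology. They showed that a single kind of obstruction, the \emph{moving cut}, determines the complexity of these problems when the topology is known. It is natural to ask whether core decomposition belongs to the same family.

\subsection{When One Cut is not Enough}

This question was recently taken up by Blin, Couto, Fernandes, Fraigniaud, Kiwi, Montealegre and Rapaport~\cite{Blin}. They identify an apparent barrier of $\tOmega(\sqrt n)$ for unconditional lower bounds on degeneracy and $k$-core, and pose the challenge of exceeding it. They also argue that the available tools, moving cuts among them, do not suffice.

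One source of difficulty is that deletion moves very little information. For a fixed $k$, each edge has to carry only one announcement. Two players who split the edges of a graph can compute its degeneracy with $\tO(n)$ bits~\cite{AGLMM}. A stronger lower bound therefore has to exploit the \emph{order} in which the announcements are made. It must do so against algorithms that spend their idle bandwidth preparing for the future.

\subsection{Our Results}

We pass the barrier by a polynomial factor.

\begin{wrapper}
\begin{theorem}\label{thm:exact}
Consider randomized CONGEST algorithms that compute the degeneracy, the core numbers, or the $k$-core for a given $k$, on $n$-node networks of diameter at most $D$. Every such algorithm needs
\begin{enumerate}
\item[(a)] $\tOmega(n^{3/4})$ rounds, for some $D=O(\log n)$;
\item[(b)] $\tOmega\big(\min\{n,(nD)^{2/3}\}\big)$ rounds, for every $D\ge 20$.
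\end{enumerate}
\end{theorem}
\end{wrapper}

Part (b) gives $\tOmega(n^{2/3})$ rounds already at constant diameter. For $D\ge\sqrt n$ it matches the algorithm of~\cite{MDM} up to polylogarithmic factors. For smaller $D$, a gap to the $O(n)$ upper bound remains.

Core numbers can be approximated within $2+\eps$ in $O(\log n)$ rounds for constant $\eps$~\cite{CSS}, and hence the degeneracy in $O(D+\log n)$ rounds. Our second result shows that every better constant than $2$ is expensive, even on sparse networks.

\begin{wrapper}
\begin{theorem}\label{thm:approx}
For every constant $\eps\in(0,1)$ and all $20\le D\le n$, approximating the degeneracy or the core numbers within a factor $2-\eps$ needs $\tOmega(\sqrt{nD})$ rounds on $n$-node networks of diameter at most $D$. This holds even on networks of degeneracy $O(1/\eps)$.
\end{theorem}
\end{wrapper}

The shortcut quality of a network, which governs the problems of~\cite{HWZ21}, is always $O(\sqrt n+D)$. Both theorems thus place core decomposition outside that class.

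\subsection{Related Work}

\noindent\textbf{Moving cuts.} The underlying simulation goes back to Peleg and Rubinovich~\cite{PR} and Das Sarma et al.~\cite{DHK}. Moving cuts were defined in~\cite{HWZ20} and turned into universal lower bounds in~\cite{HWZ21}. Our Lemma~\ref{lem:sim} is the simulation lemma of~\cite{HWZ21}, started in the middle of an execution. Moving cuts have given bounds above $\sqrt n$ for minimum-weight cycle and girth approximation~\cite{Chang,CLM}, by reductions from large disjointness instances. In Theorem~\ref{thm:exact}(a), by contrast, the cut has distance only about $n^{1/4}$, and we use it about $\sqrt n$ times.

\medskip
\noindent\textbf{Pointer chasing.} Nanongkai, Das Sarma and Pandurangan~\cite{NDP} used the round complexity of pointer chasing~\cite{NW} to prove CONGEST lower bounds for random walks. Assadi, Chen and Khanna~\cite{ACK} introduced hidden pointer chasing, in which each pointer is the answer to a communication problem. Assadi et al.~\cite{AGLMM} used a variant to prove an $\tOmega(n^{1/3})$-pass semi-streaming lower bound for degeneracy. Our hard function is of the same kind. Its analysis combines the entropy sampling argument of Nisan and Zuckerman~\cite{NZ} (see also~\cite{Vadhan}) with the inner-product extractor~\cite{CG}.

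\medskip
\noindent\textbf{Cores and circuits.} Anderson and Mayr~\cite{AM} proved that finding cores is P-complete, and that $2$ is the threshold for parallel approximation. We borrow their idea of simulating a monotone circuit by deletions, with the output fed back to the inputs. The gadgets below have additional duties: they must keep cuts small, and in the exact case store quadratically many bits per vertex set.

\subsection{Paper Outline}

Section~\ref{sec:prelims} gives the model and three tools, whose proofs are in Appendix~\ref{app}. Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:witness} defines chain gadgets and shows that they certify lower bounds. Section~\ref{sec:construct} constructs them and proves both theorems. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelims}

\subsection{Models and Problems}

\noindent\textbf{CONGEST.} The network is a connected simple graph on $n$ nodes, and $n$ is sufficiently large throughout. In each round, each node sends $w=O(\log n)$ bits to each neighbor. A node initially knows $n$, the bound $D$, the parameter $k$ if there is one, its identifier, and those of its neighbors. Local computation is unrestricted, and shared random bits are available. The \emph{state} of a node is its initial knowledge together with all messages it has received.

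\medskip
\noindent\textbf{Cores and degeneracy.} Each node must output the degeneracy, its own core number, or whether it lies in the $k$-core, depending on the problem. An $\alpha$-approximation is a number between the true value and $\alpha$ times that value. We only require each individual node to be correct with probability $2/3$.

We use two elementary certificates. A subgraph of minimum degree at least $k$ lies in the $k$-core. If the vertices can be deleted one at a time so that each has fewer than $k$ remaining neighbors when deleted, then the $k$-core is empty.

\subsection{Moving Cuts}

\begin{definition}[\cite{HWZ20,HWZ21}]
A \textbf{moving cut} between disjoint vertex sets $A$ and $B$ assigns an integer length $\ell_e\ge1$ to every edge. Its \textbf{capacity} is $\sum_e(\ell_e-1)$, and its \textbf{distance} is the $\ell$-distance from $A$ to $B$.
\end{definition}

In our applications, only edges inside $A$ and inside $B$ depend on the input, and these edges have length one. All other edges, and their lengths, are known to two players, Alice and Bob.

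\begin{lemma}\label{lem:sim}
Suppose there is a moving cut between $A$ and $B$ of capacity at most $\gamma$ and distance at least $\beta$, where $\beta\ge2$ is even. Consider a deterministic algorithm at some time $t$. Suppose Alice knows the states of all nodes outside $B$, and Bob knows the states of all nodes outside $A$. Then there is a deterministic protocol with at most $2\gamma w$ bits after which Alice knows the states of $A$, and Bob those of $B$, at time $t+\beta/2$.
\end{lemma}

\subsection{Sampling and Extraction}

A \emph{table} consists of $h$ \emph{pages}, each with $M$ \emph{cells} of $b\ge100$ bits. We fix an order on its $N=hM$ cells. An \emph{address} $s\in[M]^h$ selects one cell from each page, and $x[s]$ denotes the $hb$ selected bits of the table $x$.

Let $\cX$ be a set of tables, let $X$ be uniform on $\cX$, and let $x\in\cX$. Write
\[
p_j(x)=\Pr[X_j=x_j\mid X_1=x_1,\dots,X_{j-1}=x_{j-1}].
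\]
Cell $j$ is \emph{exposed} for $(\cX,x)$ if $p_j(x)>2^{-0.9b}$. An address is \emph{fresh} for $(\cX,x)$ if at most $h/10$ of its cells are exposed, and \emph{stale} otherwise. Put $\eta=2^{-11}$.

\begin{lemma}\label{lem:sample}
\begin{enumerate}
\item[(a)] For every address $s$ and string $v$,
\[
\Pr[\,X[s]=v\text{ and $s$ is fresh for }(\cX,X)\,]\le2^{-0.8hb}.
\]
\item[(b)] If $|\cX|\ge2^{(1-\eta)Nb}$, then the expected fraction of addresses that are stale for $(\cX,X)$ is at most $N2^{-\eta b}+2^{-h/10}$.
\end{enumerate}
\end{lemma}

Let $\F$ be the field with $2^\lambda$ elements. For a nonnegative measure $Q$, let $|Q|$ denote its total mass.

\begin{lemma}\label{lem:extract}
Let $K=d\lambda$. Let $P$ and $Q$ be nonnegative measures on $\F^d$, each with total mass at most $1$ and all point masses at most $2^{-0.8K}$. Then
\[
\sum_{v\in\F^d}P(v)\sum_{a\in\F}\Big|Q\{u:\langle v,u\rangle=a\}-\frac{|Q|}{|\F|}\Big|\le2^{\lambda-0.3K}.
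\]
\end{lemma}

\section{Technical Overview}\label{sec:overview}

This section is informal and ignores logarithmic factors.

\subsection{Using the same cut many times}

The classical hard network consists of long paths of length $L$, together with a tree that makes the diameter small. Lengthening the tree edges gives a moving cut of distance $L$ and capacity about $L$. An inner product of two strings of $b\gg L$ bits, held at opposite ends, then takes about $L$ rounds. The paths are too long to deliver anything sooner, and the tree is too narrow. Deletions can carry the strings along $b$ paths, at a cost of about $L^2$ vertices. Spending all $n$ vertices on one such instance gives $\sqrt n$.

We spend them on $r$ smaller instances, and force these to be solved in sequence. At step $\tau$, the two strings are read from two large tables. The address is the inner product computed at step $\tau-1$. The target is a lower bound of $T=rL$.

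The danger is that the tables are shipped in advance. We therefore put each table on its own \emph{island}, joined to the rest of the network by only about $b$ edges. A table of somewhat more than $Tb$ bits stays mostly hidden for the entire execution. Each address reads $h=\Theta(\log n)$ cells. This makes it polynomially unlikely that a random address was anticipated, which allows a union bound over all steps.

\subsection{The cost of a step}

A table of $Tb$ bits can be stored in the edges of a dense graph on $\sqrt{Tb}$ vertices. With $b\approx L$, one step therefore costs $L^2+\sqrt{TL}$ vertices and $L$ rounds. Balancing gives $L=n^{1/4}$, $r=\sqrt n$ and $T=n^{3/4}$.

If the diameter may be as large as $L$, we omit the tree and take $b\approx1$. A step then costs $L+\sqrt T$ vertices, which gives $T=\min\{n,(nL)^{2/3}\}$. On a sparse network the table costs $T$ vertices, which gives $T=\sqrt{nL}$.

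Dense tables force $k$ to be large, so every path vertex needs many neighbors. We provide them by one clique for each position along the paths, shared by all steps. Paths of different steps can then lend each other bandwidth. This is harmless, because the bound on leakage comes from the island boundaries.

\section{Chain Gadgets Certify Lower Bounds}\label{sec:witness}

\subsection{Lower bound witnesses}

Let $M\ge2$ be a power of two, let $\lambda=h\log M$, and let $b$ be a multiple of $\lambda$. Fixing a basis of $\F$, we identify addresses with elements of $\F$, and strings of $hb$ bits with vectors over $\F$. Given tables $X=(X_1,\dots,X_r)$ and $Y=(Y_1,\dots,Y_r)$, define
\[
s_1=0,\qquad s_{\tau+1}=\big\langle X_\tau[s_\tau],\,Y_\tau[s_\tau]\big\rangle\quad(1\le\tau\le r).
\]
Let $\chain(X,Y)$ be the first bit of $s_{r+1}$. We always assume
\begin{equation}\label{eq:params}
h\ge20\log n,\qquad b\ge\log^3n,\qquad N\le n^3,\qquad r\le n.
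\end{equation}

\begin{definition}\label{def:gadget}
Let $\beta\ge2$ be even. An $(r,\beta)$-\textbf{chain gadget} is a family of networks $G(X,Y)$ on a common set of $n$ nodes, containing disjoint \textbf{islands} $A_1,\dots,A_r,B_1,\dots,B_r$, with the following properties.
\begin{enumerate}
\item The edges inside $A_\tau$ depend only on $X_\tau$, and those inside $B_\tau$ only on $Y_\tau$. All other edges are fixed, and none joins two islands.
\item There is a fixed moving cut between $\bigcup_\tau A_\tau$ and $\bigcup_\tau B_\tau$, with length one inside the islands, of distance at least $\beta$ and capacity $\gamma\le b/w$.
\item At most $c$ edges leave each island, where $c\,w\,r\beta\le\eta Nb$.
\end{enumerate}
\end{definition}

\begin{wrapper}
\begin{lemma}\label{lem:main}
Let $v^*$ be a node of $A_1$ in an $(r,\beta)$-chain gadget. No randomized algorithm with at most $r\beta/2$ rounds lets $v^*$ output $\chain(X,Y)$ with probability at least $2/3$ for all $X,Y$.
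\end{lemma}
\end{wrapper}

The rest of this section proves the lemma. Let all tables be independent and uniform. By averaging over the random bits, it suffices to show that every deterministic algorithm is correct with probability less than $2/3$. Put $t_\tau=(\tau-1)\beta/2$. We may assume that the algorithm runs for exactly $t_{r+1}$ rounds.

\subsection{Most addresses stay fresh}

The \emph{record} of an island at time $t$ lists all messages that crossed its boundary, in either direction, in the first $t$ rounds. A table is \emph{consistent} with a record if the island, built from that table and fed the incoming messages of the record, sends the outgoing messages of the record. We call an address fresh or stale \emph{for an island at time $t$} with respect to the set of consistent tables and the actual table.

By induction on the rounds, given records occur exactly when each table is consistent with its record and the nodes outside the islands also behave as recorded. The last condition does not involve the tables. This gives the following facts.
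\begin{enumerate}
\item[(R1)] Given all records at time $t$, the $2r$ tables are independent, and each is uniform on its consistent set. Likewise, given the record of one island and all other tables, that island's table is uniform on its consistent set.
\item[(R2)] The records determine the states of all nodes outside the islands. The record and the table of an island determine the states of its nodes.
\end{enumerate}

\begin{claim}\label{cl:stale}
For every island and every $t\le t_{r+1}$, the expected fraction of stale addresses at time $t$ is at most $3/n^2$.
\end{claim}
\begin{proof}
Fix all other tables. The record is then determined by its outgoing messages, so it takes at most $2^{cwt}\le2^{\eta Nb/2}$ values. A record with fewer than $2^{(1-\eta)Nb}$ consistent tables has probability less than $2^{-\eta Nb}$. Such records therefore have total probability at most $2^{-\eta Nb/2}$. To every other record we apply (R1) and Lemma~\ref{lem:sample}(b). The expected fraction is at most
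\[
2^{-\eta Nb/2}+N2^{-\eta b}+2^{-h/10},
\]
and each term is at most $n^{-2}$ by \eqref{eq:params}.
\end{proof}

\subsection{One step per moving cut}

Let $E_\tau$ be the event that $s_\tau$ is fresh for both $A_\tau$ and $B_\tau$ at time $t_\tau$. We show that under this event, neither side can predict the next address at time $t_{\tau+1}$.

\begin{claim}\label{cl:step}
Let $1\le\tau\le r$. Let $S\subseteq\F$ be a set determined by $X$ and the records of $A_1,\dots,A_r$ at time $t_{\tau+1}$. Then
\[
\Pr[E_\tau\text{ and }s_{\tau+1}\in S]\le\E\big[|S|/|\F|\big]+n^{-2}.
\]
The same holds with $Y$ and $B_1,\dots,B_r$ in place of $X$ and $A_1,\dots,A_r$.
\end{claim}
\begin{proof}
Condition on all records at time $t_\tau$, and on all tables except $X_\tau$ and $Y_\tau$. This fixes $s=s_\tau$. By (R1), $X_\tau$ and $Y_\tau$ are independent and uniform on their consistent sets $\cX$ and $\cY$.

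Give $X_\tau$ to Alice and $Y_\tau$ to Bob. By (R2), they have the knowledge required by Lemma~\ref{lem:sim}. They can therefore reach time $t_{\tau+1}$ by a protocol with at most $2^{2\gamma w}\le2^{2b}$ transcripts. The set $S$ is a function $S(x,\pi)$ of Alice's table $x$ and the transcript $\pi$.

The pairs of tables producing $\pi$ form a rectangle. So does $E_\tau$, which is the conjunction of a condition on $X_\tau$ and a condition on $Y_\tau$. Let $\cX_\pi\times\cY_\pi$ be the intersection of the two rectangles, and define
\[
P_\pi(v)=\Pr[X_\tau\in\cX_\pi,\ X_\tau[s]=v],\qquad
Q_\pi(u)=\Pr[Y_\tau\in\cY_\pi,\ Y_\tau[s]=u].
\]
If the intersection is nonempty, $s$ is fresh for every table in $\cX_\pi$ and in $\cY_\pi$. By Lemma~\ref{lem:sample}(a), all point masses of both measures are then at most $2^{-0.8hb}$. Hence Lemma~\ref{lem:extract} gives
\begin{align*}
\Pr[\pi,\ E_\tau,\ s_{\tau+1}\in S]
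&=\sum_{x\in\cX_\pi}\frac1{|\cX|}\,Q_\pi\{u:\langle x[s],u\rangle\in S(x,\pi)\}\\
&\le\sum_{x\in\cX_\pi}\frac{|Q_\pi|}{|\cX|}\cdot\frac{|S(x,\pi)|}{|\F|}+2^{\lambda-0.3hb}.
\end{align*}
Sum over $\pi$. The first terms add up to the conditional expectation of $\mathbf 1[E_\tau]\cdot|S|/|\F|$. Since $\lambda\le b$, the second terms add up to at most $2^{3b-0.3hb}\le n^{-2}$. Averaging over the conditioning proves the claim. The statement for Bob is symmetric.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
No cell is exposed at time $0$, so $E_1$ always holds. For $\tau<r$, apply Claim~\ref{cl:step} to the set of addresses that are stale for $A_{\tau+1}$ at time $t_{\tau+1}$. Apply it again for $B_{\tau+1}$. With Claim~\ref{cl:stale}, this gives
\[
\Pr[E_\tau\text{ and not }E_{\tau+1}]\le8/n^2.
\]
Thus $E_r$ fails with probability at most $8/n$.

Finally, apply Claim~\ref{cl:step} with $\tau=r$ to the set of field elements whose first bit equals the output of $v^*$. This set contains half of $\F$. So $v^*$ is correct with probability at most $8/n+1/2+n^{-2}<2/3$.
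\end{proof}

\section{Constructing Chain Gadgets}\label{sec:construct}

We first describe a monotone circuit for $\chain$ and its layout. We then turn the circuit into a graph in two ways, one for each theorem.

\subsection{The circuit and its layout}

Let $L\ge2$ be a power of two. The \emph{zones} are the islands and $L$ \emph{layers} $Z_1,\dots,Z_L$. The \emph{adjacent} pairs of zones are $(A_\tau,Z_1)$, $(Z_j,Z_{j+1})$ and $(Z_L,B_\tau)$.

Each gate $v$ has a threshold $\theta(v)$ that is at most its number of inputs. The gate is true when at least $\theta(v)$ of its inputs are true. AND, OR, copy and constant-true gates are special cases. There are no parallel wires. A bit is represented by two gates, its \emph{$0$-rail} and its \emph{$1$-rail}, exactly one of which is true. A Boolean circuit becomes a monotone circuit on rails in the standard way, with a constant factor in size.

At the start of step $\tau$, the rails of $s_\tau$ lie in $Z_L$. The step has three parts.
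\begin{enumerate}
\item Copy these rails into $B_\tau$, and through $Z_{L-1},\dots,Z_1$ into $A_\tau$.
\item Inside each of the two islands, a \emph{lookup circuit} for each page produces the rails of the selected cell. Lookup circuits are specified later. They are the only part that depends on the tables.
\item Copy the rails of $X_\tau[s_\tau]$ through $Z_1,\dots,Z_L$, and those of $Y_\tau[s_\tau]$ into $Z_L$. Compute $s_{\tau+1}$ in $Z_L$, using $O(hb\lambda)$ gates of fan-in and fan-out at most two.
\end{enumerate}
The \emph{output gate} is the $1$-rail of the first bit of $s_{r+1}$. The $0$-rails of $s_1$ are constant-true. Its $1$-rails are copies of a gate in $Z_L$ called the \emph{alarm}. The alarm is itself a copy of the output gate, by a \emph{feedback wire}.

Without the feedback wire the circuit is acyclic. The words true and false will always refer to its evaluation with the alarm set to false. In this evaluation the output gate equals $\chain(X,Y)$.

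Every wire between zones ends in a copy gate. At most $2\lambda+2hb\le4hb$ wires cross the boundary of an island. Every zone contains the rails of at least two bits. Apart from the lookups, there are $\tO(rLb)$ gates and wires.

\begin{observation}\label{obs:order}
If $\chain(X,Y)=1$, all gates can be ordered so that each gate $v$ comes after at least $\theta(v)$ of its inputs.
\end{observation}
\begin{proof}
List the true gates in topological order. They include the output gate, so the alarm may come next. Then list the remaining gates in topological order. Each of these comes after all of its inputs.
\end{proof}

The next lemma controls the diameter without affecting the cores.

\begin{lemma}\label{lem:scaffold}
Let $H$ be a graph on at most $n/4$ vertices, partitioned into the zones. Suppose two zones are joined by an edge exactly when they are adjacent. Then $H$ can be extended to an $n$-node network with the same $j$-core for every $j\ge3$. No added edge leaves an island, and the added edges depend only on the vertex sets of the zones. The network has a moving cut of distance at least $L$ between the two groups of islands, and we may choose either
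\begin{enumerate}
\item[(i)] diameter at most $5L+9$ and capacity $0$, or
\item[(ii)] diameter $O(\log L)$ and capacity at most $L\log L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add a \emph{hub} to each zone, and join it to every original vertex of the zone by a new path of length two inside the zone. For (ii), also add a complete binary tree whose leaves are the hubs of $Z_1,\dots,Z_L$, in order. Reach $n$ nodes by attaching leaves to the hub of $Z_1$, as part of that zone.

The midpoints of the new paths have degree two. Once they are deleted, the other new vertices form a forest with no edge to $H$. So the $j$-core is unchanged for $j\ge3$. Each zone has diameter at most four, which gives both diameter bounds.

Give position $0$ to each $A_\tau$, position $j$ to $Z_j$, and position $L+1$ to each $B_\tau$. Give each tree node the position of its leftmost leaf. Let the length of an edge be the difference between the positions of its ends, or $1$ if they are equal. The distance is at least $L+1$. Only tree edges are longer than one, and each of the $\log L$ levels of the tree contributes at most $L$ to the capacity.
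\end{proof}

\paragraph{Parameters.} Let $\gamma_0=0$ under option (i) and $\gamma_0=L\log L$ under option (ii). Each construction will have at most $c_0hb$ edges leaving an island, for a constant $c_0$. Given $r$ and $L$ with $rL\le n$, set
\[
h=20\lceil\log n\rceil,\qquad b_0=\max\{\gamma_0w,\lceil\log n\rceil^3\}.
\]
Let $M$ be the least power of two that is at least $c_0wrL/\eta$. Let $b$ be the least multiple of $\lambda$ that is at least $b_0$. Since $\lambda=O(\log^2n)$, we have $b\le2b_0$. These choices satisfy \eqref{eq:params}, and also Properties 2 and 3 of Definition~\ref{def:gadget} with $\beta=L$. Note that $M=\tO(rL)$.

\subsection{Dense gadgets for exact computation}

\begin{lemma}\label{lem:dense}
Let $c_0=4$ and suppose $M\ge16b_0$. There are an integer $k\ge3$ and graphs $H(X,Y)$, partitioned into zones as in Lemma~\ref{lem:scaffold}, with
\[
\tO\big((r+L)\sqrt{Mb}+rLb\big)
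\]
vertices. They satisfy Property 1 of Definition~\ref{def:gadget}, and at most $c_0hb$ edges leave each island. If $\chain(X,Y)=1$, the $k$-core is empty. Otherwise it contains a fixed node $v^*\in A_1$.
\end{lemma}
\begin{proof}
Let $m$ be the power of two with $\sqrt{Mb_0}\le m<2\sqrt{Mb_0}$, and let $m'=M/m$. Then $m'\ge2$, $b\le m$ and $bm'\le2m$. Index the cells of a page by pairs $(i,j)\in[m]\times[m']$.

\medskip
\noindent\textbf{Lookups.} The lookup circuit for a page has the following gates.
\begin{itemize}
\item Each rail of each bit of $i$ has $b+1$ copies, called its \emph{drivers}.
\item For each $i$, the \emph{row} $\rho_i$ is the AND of all drivers of the rails that spell $i$. A spare row $\rho_*$ is the AND of all drivers of both rails of the first bit.
\item For each $j$, the \emph{selector} $\sigma_j$ is the AND of the rails that spell $j$.
\item For $j\in[m']$, $t\in[b]$ and $a\in\{0,1\}$, the \emph{column} $(j,t,a)$ has threshold two. Its inputs are $\sigma_j$, $\rho_*$, and every $\rho_i$ such that bit $t$ of cell $(i,j)$ equals $a$.
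\item The $a$-rail of output bit $t$ is the OR of the columns $(j,t,a)$ over all $j$.
\end{itemize}
Exactly one row and one selector are true, and $\rho_*$ is false. So exactly $b$ columns are true, and they spell the selected cell. The spare row ensures that every column has at least two inputs. The lookup has $\tO(m)$ gates, and $\tO(m)$ wires other than those leaving drivers and rows. Only wires from rows to columns depend on the table.

\medskip
\noindent\textbf{Buffers.} Deletions travel along edges in both directions, so we must prevent a gate from being triggered by the gates it feeds. Consider any gate $v$ of the whole circuit that is neither a driver nor a row, and let $f$ be its fan-out. Insert $f+1$ copies of $v$, and a gate $v'$ that is the AND of these copies. Let $v'$ take over the $f$ outgoing wires of $v$. The new gates lie in the zone of $v$. No truth value changes, and Observation~\ref{obs:order} still holds.

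Let $H_0$ be the undirected graph of the resulting circuit, including the feedback wire. We claim:
\begin{equation}\label{eq:stable}
\text{if $\chain(X,Y)=0$, every false gate $v$ has fewer than $\theta(v)$ true neighbors in $H_0$.}
\end{equation}
The output gate is false here, so every false gate, including the alarm, has fewer true inputs than its threshold. It remains to account for the gates it feeds.
\begin{itemize}
\item A false buffered gate feeds only its own copies, which are false.
\item A false inserted copy, or a false driver, feeds only AND gates, which are false.
\item A false gate $v'$ has threshold $f+1$, no true input, and only $f$ outgoing wires.
\item A false row has at least $b+1$ false inputs, namely the drivers of a false rail. It feeds at most $b$ true columns.
\end{itemize}
This proves \eqref{eq:stable}.

\medskip
\noindent\textbf{Equalizing thresholds.} All degrees in $H_0$ are $O(m\log m)$. Choose an even $k=O(m\log m)$, independent of the tables, such that they are at most $k/2-1$. Add to each zone a clique on $k$ ordered vertices. Join each gate $v$ to
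\[
k-1+\theta(v)-\deg_{H_0}(v)
\]
vertices of the clique in its zone. This number lies between $k/2$ and $k-1$. In each zone, designate two bits. The two rails of the second designated bit use a final segment of the clique, and all other gates use an initial segment. This defines $H(X,Y)$, in which each gate has degree $k-1+\theta(v)$.

Suppose $\chain(X,Y)=1$. Delete the gates in the order of Observation~\ref{obs:order}. Each has at most $k-1$ remaining neighbors when deleted. Only disjoint $k$-cliques are left, so the $k$-core is empty.

Suppose $\chain(X,Y)=0$, and consider the subgraph induced by the false gates and all cliques. By \eqref{eq:stable}, each false gate has degree at least $k$ in it. Each designated bit has a false rail, and these two rails together cover the clique of their zone. So every clique vertex also has degree at least $k$. We take $v^*$ to be a clique vertex of $A_1$.

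The cliques contain $(2r+L)k$ vertices, the buffered lookups contain $\tO(rm)$, and the rest of the circuit contains $\tO(rLb)$. The edges between zones are exactly the wires between zones. Only edges inside an island depend on its table.
\end{proof}

\subsection{Sparse gadgets for approximation}

\begin{lemma}\label{lem:sparse}
Let $\kappa\ge2$ be a constant and let $c_0=4\kappa^2$. There are graphs $H(X,Y)$, partitioned into zones as in Lemma~\ref{lem:scaffold}, with $\tO(rb(M+L))$ vertices and degeneracy at most $2\kappa+1$. They satisfy Property 1 of Definition~\ref{def:gadget}, and at most $c_0hb$ edges leave each island. If $\chain(X,Y)=1$, the degeneracy is at most $\kappa+1$. Otherwise a fixed node $v^*\in A_1$ lies in the $2\kappa$-core.
\end{lemma}
\begin{proof}
\textbf{Lookups.} All gates now have fan-in at most two. For each cell of a page, a tree of AND gates computes a selector that is true when this cell is addressed. A spare gate is the AND of both rails of one address bit, so it is false.

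The $a$-rail of output bit $t$ is a tree of OR gates with one leaf per cell. This leaf copies the cell's selector if bit $t$ of the cell equals $a$, and copies the spare gate otherwise. The lookup has $O(Mb)$ gates, and $O(Mb)$ wires that are present for some table.

\medskip
\noindent\textbf{Tracks.} A \emph{bundle} is an independent set of $\kappa$ vertices. Each zone gets one bundle, its \emph{anchor}. Each gate becomes a \emph{track}: a sequence of bundles in its zone, with consecutive bundles completely joined and the last bundle completely joined to the anchor.

A vertex \emph{taps} a gate by being joined to all vertices of one bundle of that gate's track. We reserve $\kappa^2$ bundles for each wire that might leave the gate, so that each bundle is tapped by at most one vertex. Every track has at least one bundle. The first bundle of a gate is attached as follows.
\begin{itemize}
\item For a copy or AND gate, each of its vertices taps every input of the gate.
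\item For an OR gate, each of its vertices is joined to $\kappa$ private \emph{helpers}. Each helper taps both inputs.
\item For a constant-true gate, no further edges are added.
\end{itemize}
This defines $H(X,Y)$. It has the stated size and satisfies Property 1. A wire between zones ends in a copy gate, so it yields $\kappa^2$ edges.

Suppose $\chain(X,Y)=1$. Process the gates in the order of Observation~\ref{obs:order}. For each gate, delete its helpers and then its bundles from first to last. A helper has lost at least one of its two tapped bundles, so it has at most $\kappa+1$ remaining neighbors. The remaining neighbors of a track vertex are the next bundle (or the anchor) and at most one tapping vertex. These also number at most $\kappa+1$. The anchors are isolated at the end, so the degeneracy is at most $\kappa+1$.

For arbitrary tables, we may delete the track of the alarm first, since its vertices have degree at most $2\kappa+1$. We then continue as above in topological order. So the degeneracy never exceeds $2\kappa+1$.

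Suppose $\chain(X,Y)=0$. Keep the anchors, and the tracks and helpers of all false gates. Both inputs of a false OR gate are false, so each of its helpers keeps $2\kappa$ neighbors. Each kept track vertex has $\kappa$ neighbors in the next bundle or anchor. It has $\kappa$ more in the previous bundle, among its helpers, or in the track of a false input. Each zone has at least two false gates, so each anchor vertex keeps $2\kappa$ neighbors as well. We take $v^*$ in the anchor of $A_1$.
\end{proof}

\subsection{Putting it all together}

Whenever $H(X,Y)$ has at most $n/4$ vertices, Lemma~\ref{lem:scaffold} extends it to an $(r,L)$-chain gadget. An algorithm for any of the problems in question lets $v^*$ determine $\chain(X,Y)$. By Lemma~\ref{lem:main}, it needs more than $rL/2$ rounds. It remains to choose $r$ and $L$. Below, $C$ is a constant large enough to absorb the logarithmic factors in the vertex counts.

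\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We use Lemma~\ref{lem:dense}. For part (a), take option (ii) of Lemma~\ref{lem:scaffold}, so that $b=\tO(L)$. The number of vertices is
\[
\tO\big((r+L)L\sqrt r+rL^2\big).
\]
This is at most $n/4$ for a power of two $L=\Theta(n^{1/4})$ and $r=\lfloor\sqrt n/\log^Cn\rfloor$. The diameter is $O(\log n)$, and $rL/2=\tOmega(n^{3/4})$.

For part (b), take option (i), so that $b=\tO(1)$. Let $L$ be the largest power of two with $L\le\min\{(D-9)/5,\sqrt n\}$, and let $r=\lfloor n^{2/3}L^{-1/3}/\log^Cn\rfloor$. The number of vertices is
\[
\tO\big(r^{3/2}L^{1/2}+L^{3/2}r^{1/2}+rL\big).
\]
Since $L\le\sqrt n$, each of the three terms is at most $n/\log^{C/2}n$, so the total is at most $n/4$. The diameter is at most $D$, and
\[
rL/2=\tOmega\big((nL)^{2/3}\big)=\tOmega\big(\min\{n,(nD)^{2/3}\}\big).
\]
In both parts $r=\tOmega(\sqrt n)$, $M\ge rL$ and $b_0=\tO(L)$. Hence the hypothesis $M\ge16b_0$ holds.
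\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Use Lemma~\ref{lem:sparse} with $\kappa=\lceil2/\eps\rceil$, and option (i). Since $2\kappa/(\kappa+1)>2-\eps$, an approximation of the degeneracy or of the core number of $v^*$ distinguishes the two cases. The number of vertices is $\tO(r^2L)$.

Let $L$ be the largest power of two with $L\le\min\{(D-9)/5,\ n/\log^{2C}n\}$, and let $r=\lfloor\sqrt{n/L}/\log^Cn\rfloor\ge1$. Then there are at most $n/4$ vertices, the diameter is at most $D$, and $rL/2=\tOmega(\sqrt{nD})$.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:conclusion}

Cores and degeneracy are polynomially harder than MST in CONGEST, and need nearly linear time once the diameter reaches $\sqrt n$. The proof adds up many small moving-cut delays in a single execution. Several questions remain.

\medskip\noindent\textbf{Small diameter.} For logarithmic diameter, the complexity lies between $\tOmega(n^{3/4})$ and $O(n)$. Is there an algorithm with $O(n^{1-\delta})$ rounds for some $\delta>0$? Theorem~\ref{thm:exact}(b) shows that its running time would have to become nearly linear by $D=\sqrt n$.

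\medskip\noindent\textbf{Sparse networks.} Is the bound $\tOmega(\sqrt{nD})$ of Theorem~\ref{thm:approx} tight for constant degeneracy?

\medskip\noindent\textbf{Other problems.} Lemma~\ref{lem:main} does not refer to cores, and applies to any problem that can evaluate the circuit of Section~\ref{sec:construct} within the same vertex budget. We do not know how to do this for directed reachability or maximum flow.

\appendix
\section{Deferred Proofs of Section~\ref{sec:prelims}: Preliminaries}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
Let $d(v)$ be the minimum of $\beta$ and the $\ell$-distance from $A$ to $v$. It equals $0$ on $A$ and $\beta$ on $B$, and does not depend on the edges inside these sets. We maintain that after $i\le\beta/2$ further rounds, Alice knows the states of $\{v:d(v)<\beta-i\}$ and Bob those of $\{v:d(v)>i\}$. This holds for $i=0$, and for $i=\beta/2$ it implies the lemma.

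In round $i$, Alice lacks only messages from a node $u$ to a node $v$ with $d(v)<\beta-i<d(u)$. Since $d(u)>\beta-i\ge i$, Bob knows the previous state of $u$, and he sends her the message. An edge $e=\{u,v\}$ satisfies these inequalities for at most $|d(u)-d(v)|-1\le\ell_e-1$ values of $i$, if any. So Bob sends at most $\gamma w$ bits in total.

Likewise, Bob lacks only messages from $u$ to $v$ with $d(u)<i<d(v)$. Alice knows these, and they total at most $\gamma w$ bits. Which messages are sent does not depend on the input.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
(a) Fix a set $J$ of at least $0.9h$ of the cells selected by $s$, and reveal all cells of $X$ in order. Consider a cell in $J$. Whatever the earlier cells contain, the probability that it takes its prescribed value and is not exposed is at most $2^{-0.9b}$. So this happens for all of $J$ with probability at most $2^{-0.81hb}$. A union bound over the at most $2^h$ sets $J$ gives the claim, since $b\ge100$.

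(b) The product of the numbers $p_j(x)$ is $1/|\cX|$. Hence
\[
\sum_{j=1}^N\big(b+\log p_j(x)\big)\le\eta Nb.
\]
A cell has $2^b$ possible values, so $\Pr[p_j(X)<2^{-(1+\eta)b}]\le2^{-\eta b}$ for each $j$. Except with probability $N2^{-\eta b}$, every term of the sum is therefore at least $-\eta b$. An exposed cell contributes more than $0.1b$, so in this case at most $20\eta N$ cells are exposed.

For a uniform address, the number of exposed cells is then a sum of $h$ independent indicators with mean at most $20\eta h$. By the Chernoff bound, it exceeds $h/10$ with probability at most $(200e\eta)^{h/10}\le2^{-h/10}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Let $\chi$ be a nontrivial additive character of $\F$, and put $\hat Q(v)=\sum_uQ(u)\chi(\langle v,u\rangle)$. By Fourier inversion on $\F$, the inner sum in the lemma is at most $\sum_{z\in\F\setminus\{0\}}|\hat Q(zv)|$. For $z\ne0$, the Cauchy--Schwarz inequality and Parseval's identity give
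\[
\sum_vP(v)\,|\hat Q(zv)|\le\|P\|_2\cdot2^{K/2}\|Q\|_2\le2^{-0.4K}\cdot2^{0.5K}\cdot2^{-0.4K}=2^{-0.3K}.
\]
Summing over $z$ completes the proof.
\end{proof}

\end{document}
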